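\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\ov}{\overline}

\title{Supersingular loci and an integral Lefschetz property for some unitary Shimura varieties}
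\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the integral homology of compact Shimura varieties for $\U(n,1)$ in degrees $i\le n/2$. We prove that, modulo torsion, it is generated by cycles lying on the Hecke translates of one Shimura subvariety of dimension $2\lceil i/2\rceil$, up to an explicit denominator which does not depend on the level. This gives an integral form of the Harris--Li conjecture in these degrees. As applications, we obtain a Lefschetz property modulo $\ell$ and we show that classes of low degree have bounded divisibility in the congruence tower. We also show that the statement is false if torsion is included.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d\ge 2$ and let $E/F$ be a quadratic CM extension. Let $V$ be a hermitian space over $E$ which has signature $(n,1)$ at one real place $\tau$ and is positive definite at the others. Put $\G=\U(V)$. To a small compact open subgroup $K\subset \G(\A_f)$ one attaches the smooth projective variety
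\[
X_K=\G(F)\backslash \big(\B^n\times \G(\A_f)/K\big),
\]
where $\B^n$ is the complex ball of dimension $n$. Let $W\subset V$ be a subspace of signature $(m,1)$ at $\tau$, and let $\rH=\U(W)$ act trivially on $W^\perp$. For an open subgroup $K'\subset K$ and $g\in \G(\A_f)$ we have a Hecke translate of the Shimura variety of $\rH$,
\[
j_g: Y_{g,K'}:=\rH(F)\backslash \big(\B^m\times \rH(\A_f)/(gK'g^{-1}\cap \rH(\A_f))\big)\longrightarrow X_K,\qquad [z,h]\longmapsto [z,hg].
\]

These translates, taken together, behave like a linear section of $X_K$. More precisely, the map
\begin{equation}\label{eq:rational}
\bigoplus_{g\in \G(\A_f)} H_i(Y_{g,K'},\Q)\longrightarrow H_i(X_K,\Q)
\end{equation}
is surjective for $i\le m$. In degree one this goes back to Oda \cite{Oda}. The general statement was conjectured by Harris and Li \cite{HL} and proved by Venkataramana \cite{Ven}. Analogues for real hyperbolic manifolds and for non-compact quotients are obtained in \cite{Ber,BC,NR}.

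All these results concern coefficients of characteristic zero. For each level, the surjectivity of \eqref{eq:rational} says that the cycles on the $Y_{g,K'}$ generate a subgroup of finite index in $H_i(X_K,\Z)$. It gives no control of this index, or of the primes dividing it, as the level varies. The torsion vanishing theorems of \cite{CS,Boy} do not give such control either, since the classes below the middle degree lie outside the generic part. The goal of this article is to solve the integral problem, modulo torsion and up to a uniform denominator, in degrees $i\le n/2$.

\subsection{Main results}

We write $M_{\tf}$ for the quotient of an abelian group $M$ by its torsion subgroup. For $i\ge 1$ we put
\[
b(i,d):=8d(i+1)(2i+1),\qquad e(i,d):=\mathrm{lcm}\big(1,2,\dotsc,b(i,d)\big)^{5i^3}.
\]

\begin{theorem}\label{thm:main}
Suppose that $1\le i\le n/2$ and $m\ge 2\lceil i/2\rceil$. Then for every small level $K$ and every open subgroup $K'\subset K$, the cokernel of
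\[
\bigoplus_{g\in \G(\A_f)} H_i(Y_{g,K'},\Z)\longrightarrow H_i(X_K,\Z)_{\tf}
\]
is killed by $e(i,d)$.
\end{theorem}

The integer $e(i,d)$ does not depend on $n$, $E$, $V$, $W$, $K$ or $K'$. In particular the cokernel has no $\ell$-torsion when $\ell>b(i,d)$, even if $\ell$ divides the level. No localization at a maximal ideal of the Hecke algebra is needed. For even $i$ the condition on $m$ is the same as in the rational theorem, and for odd $i$ we need one more dimension.

The passage to $H_i(X_K,\Z)_{\tf}$ is necessary (see section \ref{sec:torsion}).

\begin{proposition}\label{prop:counter}
Suppose that $W\ne V$. Then the exponent of the cokernel of
\[
\bigoplus_{g\in \G(\A_f)} H_1(Y_{g,K},\Z)\longrightarrow H_1(X_K,\Z)
\]
is unbounded as $K$ varies.
\end{proposition}

We do not obtain the integral statement in the whole range of the rational one. The degrees $n/2<i<n$ are not treated, and we do not determine the best denominator. We also leave open whether the torsion classes of higher degree which survive in the whole congruence tower are detected on the $Y_{g,K'}$.

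\subsection{Ideas of the proof}

We work with one prime $\ell$ at a time and reduce the Shimura variety modulo an auxiliary prime $\mathfrak p\mid p$ of $F$ which is inert in $E$. The special fiber has one Ekedahl--Oort stratum $\cS_t$ in each dimension $t$, and all the strata are smooth and affine. By Artin's vanishing theorem, a class of degree $i$ with torsion coefficients is determined by its restriction to the union of the strata of dimension at most $i$. If $i\le n/2$, these strata are supersingular. By the work of Vollaard and Wedhorn \cite{VW}, they are then disjoint unions of Coxeter varieties of finite unitary groups. Only the number of components depends on the level.

Lusztig \cite{Lus} computed the eigenvalues of Frobenius on the cohomology of Coxeter varieties. His result shows that in degree $i$ the weight $i$ occurs on a single stratum, the one of dimension $\lceil i/2\rceil$. Each component of the closure of this stratum comes from a Hecke translate of the Shimura variety of $\rH$. To make the argument integral, we need to bound the torsion in the cohomology of Coxeter varieties (proposition \ref{prop:coxtorsion}) and the congruences between the eigenvalues. Both are controlled by the integers $(-p)^j-1$ for $j\le 2i+1$. Finally we choose $p$ so that these integers have bounded $\ell$-adic valuation.

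Lusztig's computation was applied to the rational cohomology of these supersingular loci by Muller \cite{Mul}. The relation between Bruhat--Tits strata and special cycles is due to Kudla and Rapoport \cite{KR}. Our bound for the torsion of Coxeter varieties follows the method of Bonnaf\'e--Rouquier \cite{BR} and Dudas \cite{Dud}, which treats the cuspidal part and the Harish-Chandra restrictions separately.

\subsection{Applications}

\textit{Restriction modulo $\ell$.} Let $\ell>b(i,d)$. If an integral class of degree $i\le n/2$ is not divisible by $\ell$ modulo torsion, then its reduction modulo $\ell$ is non-zero on some $Y_{g,K'}$ (corollary \ref{cor:modl}).

\medskip

\textit{Congruence towers.} Theorem \ref{thm:main} has content even when $W=V$. In that case it says that, after multiplication by $e(i,d)$ and modulo torsion, every homology class of degree $i\le n/2$ lifts to every congruence cover. Hence a cohomology class of infinite order in these degrees never becomes arbitrarily divisible in the tower, and it survives in completed cohomology (corollary \ref{cor:tower}). The situation is different for the stable classes of $\mathrm{SL}_N$. Calegari \cite{Cal} showed that they become infinitely divisible in the $\ell$-congruence tower exactly when a certain $\ell$-adic zeta value is non-zero.

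\section*{Notation}

\begin{itemize}
\item $\A_f$ is the ring of finite adeles of $F$. A superscript $p$ or $\mathfrak p$ removes the corresponding components.
\item A compact open subgroup $K\subset \G(\A_f)$ is \emph{small} if, for some integer $M\ge 3$, it stabilizes a lattice in $V$ and acts trivially on it modulo $M$.
\item $\ell$ and $p$ are distinct primes, $p$ is odd, and $u:=-p$.
\item $\Lambda:=\Q_\ell/\Z_\ell$.
\item The cohomology of a variety over $\F_{p^2}$ means the \'etale cohomology of its base change to $\ov\F_p$. The geometric Frobenius of $\F_{p^2}$ is denoted by $\Phi$.
\item By \emph{Artin vanishing} we mean the following statement. If $U$ is smooth and affine of pure dimension $t$ over $\ov\F_p$, then $H^k(U,R)=0$ for $k>t$ and $H^k_c(U,R)=0$ for $k<t$, where $R\in\{\F_\ell,\Z_\ell,\Q_\ell,\Lambda\}$.
\end{itemize}

\section{Generalities on Coxeter varieties of unitary groups}

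\subsection{Geometry and eigenvalues of Frobenius}

Let $t\ge 0$ and let $\mathsf V$ be a non-degenerate hermitian space of dimension $2t+1$ over $\F_{p^2}$. Its unitary group $G_t$ has order
\begin{equation}\label{eq:order}
\gamma_t=\pm\, p^{t(2t+1)}\prod_{j=1}^{2t+1}(u^j-1).
\end{equation}
For $1\le a\le t$, let $P_a\subset G_t$ be the stabilizer of a totally isotropic subspace of dimension $a$ and let $U_a$ be its unipotent radical. We have $P_a/U_a\simeq \mathrm{GL}_a(\F_{p^2})\times G_{t-a}$.

Extend the form to $\mathsf V\otimes\ov\F_p$, linearly in one variable and $p$-linearly in the other. The subspaces of dimension $t$ on which it vanishes are the points of a variety $\ov C_t$ over $\F_{p^2}$. Let $C_t\subset \ov C_t$ be the open locus of those subspaces which contain no non-zero vector of $\mathsf V$.

\begin{theorem}[{\cite[\S 2]{Vol}, \cite[\S 4]{VW}}]\label{thm:coxgeom}
The variety $\ov C_t$ is smooth, projective and geometrically irreducible of dimension $t$. The open subset $C_t$ is the Deligne--Lusztig variety of a Coxeter element for $G_t$. There is a $G_t$-equivariant stratification
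\[
\ov C_t\setminus C_t=\coprod_{a=1}^t G_t\times_{P_a}C_{t-a},
\]
where $P_a$ acts on $C_{t-a}$ through $G_{t-a}$.
\end{theorem}

\begin{theorem}[{\cite[\S\S 2, 6, 7]{Lus}}]\label{thm:lusztig}
The variety $C_t$ has the following properties.
\begin{enumerate}
\item It is affine.
\item For $1\le a\le t$ there is an isomorphism over $\ov\F_p$
\[
U_a\backslash C_t\simeq \mathbb G_m\times\Omega_a\times C_{t-a},
\]
where $\Omega_a$ is the complement of the $\F_{p^2}$-rational hyperplanes in $\mathbb P^{a-1}$.
\item The action of $\Phi$ on $H^*_c(C_t,\Q_\ell)$ is semisimple. For $0\le k<t$ its eigenvalues on $H_c^{t+k}$ are $u^{2k}$ and $u^{2k+1}$. On $H_c^{2t}$ it acts by $u^{2t}$.
\end{enumerate}
\end{theorem}

\subsection{A bound for the torsion}

The auxiliary prime $p$ will depend on the level, so we need a bound with an explicit dependence on $p$.

\begin{proposition}\label{prop:coxtorsion}
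The torsion subgroup of $H^*_c(C_t,\Z_\ell)$ is killed by $\gamma_t^{2t}$.
\end{proposition}

\begin{proof}
We argue by induction on $t$. The variety $C_0$ is a point, so suppose that $t\ge1$ and write $G=G_t$ and $\gamma=\gamma_t$. By Artin vanishing for $\F_\ell$, the group $H^k_c(C_t,\Z_\ell)$ is torsion free for $k\le t$. Fix $k>t$ and let $T$ be the torsion subgroup of $H^k_c(C_t,\Z_\ell)$.

Let $\varepsilon\in\Q[G]$ be the sum of the central idempotents of the cuspidal irreducible characters. These are the characters of the representations with no non-zero $U_a$-fixed vector for any $a$. We have $\gamma\varepsilon\in\Z[G]$.

\medskip
\textbf{Step 1:} The element $\gamma^{2t}\varepsilon$ kills $T$.

The element $\gamma\varepsilon$ kills $\Z[G/U_a]$. Hence it kills every module induced from a module over $P_a/U_a$, and every subquotient of such a module. Put $\partial=\ov C_t\setminus C_t$. Since $H^k(C_t,\Z_\ell)=0$, we have exact sequences
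\[
H^{k-1}(\partial,\Z_\ell)\longrightarrow H^k_c(C_t,\Z_\ell)\longrightarrow H^k(\ov C_t,\Z_\ell),\qquad
H^k_\partial(\ov C_t,\Z_\ell)\longrightarrow H^k(\ov C_t,\Z_\ell)\longrightarrow 0.
\]
The stratification in theorem \ref{thm:coxgeom} gives filtrations of length $t$ on $H^{k-1}(\partial,\Z_\ell)$ and on $H^k_\partial(\ov C_t,\Z_\ell)$. Their graded pieces are subquotients of
\[
\mathrm{Ind}_{P_a}^G H_c^{k-1}(C_{t-a},\Z_\ell)\qquad\text{and}\qquad \mathrm{Ind}_{P_a}^G H^{k-2a}(C_{t-a},\Z_\ell)(-a)
\]
respectively, where we use purity for the second one. Thus $(\gamma\varepsilon)^{2t}=\gamma^{2t}\varepsilon$ kills $H^k_c(C_t,\Z_\ell)$.

\medskip
\textbf{Step 2:} The element $\gamma^{2t}(1-\varepsilon)$ kills $T$.

Let $\pi_a\in\Z_\ell[G]$ be the averaging idempotent of the $p$-group $U_a$. Then $\pi_aT$ is the torsion subgroup of $H^k_c(U_a\backslash C_t,\Z_\ell)$. The variety $\mathbb G_m\times\Omega_a$ is the complement of a hyperplane arrangement, so its cohomology is torsion free. By theorem \ref{thm:lusztig}(2), the K\"unneth formula and the induction hypothesis, $\pi_aT$ is killed by $\gamma_{t-a}^{2(t-a)}$. This integer divides $\gamma^{2t-2}$.

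Let $\OO$ be the ring of integers of a finite extension of $\Q_\ell$ which splits $G$. Choose a stable lattice $L_\chi$ in each irreducible representation $\chi$ and put $\mathfrak M=\prod_\chi \mathrm{End}_\OO(L_\chi)$. Fourier inversion gives
\[
\gamma\,\mathfrak M\subset\OO[G]\subset\mathfrak M.
\]
A non-zero idempotent of $\mathrm{End}_\OO(L_\chi)$ generates the whole ring as a two-sided ideal. Hence the two-sided ideal of $\mathfrak M$ generated by $\pi_1,\dotsc,\pi_t$ is $(1-\varepsilon)\mathfrak M$. It follows that $\gamma^2(1-\varepsilon)$ is a sum of elements $x\pi_ay$ with $x,y\in\OO[G]$. Each element $\gamma^{2t-2}x\pi_ay$ kills $T\otimes_{\Z_\ell}\OO$, which proves the claim.

\medskip
Adding the two elements, we see that $\gamma^{2t}$ kills $T$.
\end{proof}

\begin{corollary}\label{cor:polynomial}
For $0\le k<t$, the group $H_c^{t+k}(C_t,\Lambda)$ is killed by
\[
\gamma_t^{2t}\,(\Phi-u^{2k})(\Phi-u^{2k+1}).
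\]
\end{corollary}

\begin{proof}
This group is an extension of the torsion subgroup of $H_c^{t+k+1}(C_t,\Z_\ell)$ by a quotient of $H_c^{t+k}(C_t,\Q_\ell)$. We apply proposition \ref{prop:coxtorsion} to the former and theorem \ref{thm:lusztig}(3) to the latter.
\end{proof}

\section{Unitary Shimura varieties at inert primes}

Throughout this section we fix $W\subset V$, the levels $K'\subset K$, and an orthogonal basis of $W^\perp$.

\subsection{Integral models}\label{sec:models}

We use the PEL variant of $X_K$ studied in \cite{RSZ} and \cite[\S 4]{LTXZZ}. Let $\T$ be the $\Q$-torus of elements of $E^\times$ whose norm to $F$ is rational. Fix a CM type of $E$ and a principal congruence subgroup $K_\T$ of level at least $3$ in the finite adelic points of $\T$. Let $\mathcal T$ be the finite set of points of the Shimura variety of $\T$ at this level. The group $\T\times\mathrm{Res}_{F/\Q}\G$ carries a PEL Shimura datum, whose Shimura variety at level $K_\T\times K$ has complex points $\mathcal T\times X_K$.

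We call a prime $\mathfrak p\mid p$ of $F$ \emph{good} if it satisfies the following conditions.
\begin{enumerate}
\item[(G1)] $F_{\mathfrak p}=\Q_p$ and $\mathfrak p$ is inert in $E$.
\item[(G2)] $p$ is odd, unramified in $E$, and prime to the level of $K_\T$.
\item[(G3)] $K=K_pK^p$ and $K'=K_pK'^p$, where $K_p$ is the stabilizer of a self-dual lattice in $V\otimes\Q_p$. This lattice is the sum of a lattice in $W\otimes\Q_p$ and of the lattice spanned by the fixed basis of $W^\perp$.
\end{enumerate}
Conditions (G2) and (G3) exclude only finitely many primes.

Let $\mathfrak p$ be good, and choose an isomorphism $\C\simeq\ov\Q_p$ under which $\tau$ induces $\mathfrak p$. The PEL moduli problem defines a smooth integral model, which is projective because $d\ge2$ (\cite[\S 4.1]{RSZ}, \cite[\S 4.1]{LTXZZ}). It classifies pairs $(A_0,A)$ of polarized abelian schemes with an action of $\OO_E$ and a level structure, where $A_0$ has complex multiplication. We denote its special fiber over $\ov\F_p$ by $\cS$.

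For $g\in\G(\A_f^p)$, the variety $\mathcal T\times Y_{g,K'}$ has a model of the same kind, with special fiber $\mathcal Y_g$. The map $j_g$ extends to these models. It is given by
\[
(A_0,A)\longmapsto (A_0,A\times A_0^{\,n-m}),
\]
followed by translation of the level structure by $g$. By smooth and proper base change we have isomorphisms
\begin{equation}\label{eq:comparison}
H^i(\mathcal T\times X_K,R)\simeq H^i(\cS,R),\qquad H^i(\mathcal T\times Y_{g,K'},R)\simeq H^i(\mathcal Y_g,R)
\end{equation}
for $R\in\{\Q_\ell,\Lambda\}$. They are compatible with $j_g^*$ and with the map $\Q_\ell\to\Lambda$.

\subsection{Ekedahl--Oort strata and the supersingular locus}

The flag variety of our Shimura datum is $\mathbb P^n$, so the Ekedahl--Oort strata are indexed by the integers $0,\dotsc,n$.

\begin{theorem}[\cite{ViW,GK}]\label{thm:EO}
The Ekedahl--Oort stratification has the form $\cS=\coprod_{t=0}^n\cS_t$, where $\cS_t$ is smooth and affine of pure dimension $t$. The subsets $Z_t:=\bigcup_{t'\le t}\cS_{t'}$ are closed.
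\end{theorem}

The affineness is the theorem of Goldring and Koskivirta for proper Shimura varieties of Hodge type.

\begin{corollary}\label{cor:weakL}
For $0\le i\le n$, the restriction map $H^i(\cS,\Lambda)\to H^i(Z_i,\Lambda)$ is injective.
\end{corollary}

\begin{proof}
By Artin vanishing, $H^i_c(\cS_t,\Lambda)=0$ for $t>i$. Hence $H^i_c(\cS\setminus Z_i,\Lambda)=0$.
\end{proof}

Let $V^{(\mathfrak p)}$ be the totally definite hermitian space which is isomorphic to $V$ at all finite places other than $\mathfrak p$, and put $\I=\U(V^{(\mathfrak p)})$. We identify $\I(\A_f^{\mathfrak p})$ with $\G(\A_f^{\mathfrak p})$. A lattice $L$ in $V^{(\mathfrak p)}\otimes_F F_{\mathfrak p}$ is a \emph{vertex lattice} if $pL^\vee\subset L\subset L^\vee$. Its \emph{type} is the dimension of $L^\vee/L$ over $\F_{p^2}$, which is odd. The group $\I(F_{\mathfrak p})$ acts transitively on the vertex lattices of a given type.

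Let $\cN$ be the reduced subscheme of the Rapoport--Zink space of supersingular unitary $p$-divisible groups of signature $(1,n)$ for $\Q_{p^2}/\Q_p$, with quasi-isogeny of height zero. It is a scheme over $\F_{p^2}$, and $\I(F_{\mathfrak p})$ acts on it over $\F_{p^2}$.

\begin{theorem}[\cite{BW,VW,RZ,RSZ}]\label{thm:ss}
\leavevmode
\begin{enumerate}
\item The scheme $\cN$ has an $\I(F_{\mathfrak p})$-equivariant stratification by locally closed subschemes $\cN_L^\circ$, indexed by the vertex lattices. Let $\cN_L$ be the closure of $\cN_L^\circ$. If $L$ has type $2t+1$, then $(\cN_L,\cN_L^\circ)\simeq(\ov C_t,C_t)$ over $\F_{p^2}$.
\item The reduced supersingular locus of $\cS$ is isomorphic to the base change to $\ov\F_p$ of
\begin{equation}\label{eq:unif}
\mathcal T\times \I(F)\backslash\big(\cN\times\G(\A_f^{\mathfrak p})/K^{\mathfrak p}\big).
\end{equation}
\item The stratum $\cS_t$ is supersingular if and only if $t\le n/2$. In this case it is the image in \eqref{eq:unif} of the strata $\cN_L^\circ$ with $L$ of type $2t+1$.
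\end{enumerate}
\end{theorem}

Assertion (2) is the uniformization theorem of \cite[Chapter 6]{RZ}, in the form given in \cite[\S 8]{RSZ}. Assertions (1) and (3) are proved in \cite{VW}, using \cite{BW}. They only involve the $p$-divisible group $A[\mathfrak p^\infty]$, so by (G1) they apply to our field $F$.

The stabilizer in $\I(F)$ of a pair $(L,gK^{\mathfrak p})$ is finite because $V^{(\mathfrak p)}$ is totally definite. It is therefore trivial, since $K$ is small. We give the supersingular locus the $\F_{p^2}$-structure \eqref{eq:unif}, and from now on $\Phi$ refers to this structure. For $t\le n/2$ we obtain the following description over $\F_{p^2}$.
\begin{itemize}
\item The stratum $\cS_t$ is a finite disjoint union of copies of $C_t$.
\item Let $\widetilde Z_t$ be the disjoint union of the corresponding copies of $\ov C_t$. There is a finite morphism $\nu_t:\widetilde Z_t\to Z_t$ which is an isomorphism over $\cS_t$.
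\end{itemize}

\subsection{Strata and Shimura subvarieties}

\begin{lemma}\label{lem:factor}
Suppose that $2t\le m$. Then the restriction of $\widetilde Z_t\to\cS$ to each connected component factors through $j_g:\mathcal Y_g\to\cS$ for some $g\in\G(\A_f^p)$.
\end{lemma}

\begin{proof}
We have $V^{(\mathfrak p)}=W^{(\mathfrak p)}\oplus W^\perp$. Let $\cN'$ be the analogue of $\cN$ for $W$. Taking the product with $n-m$ copies of $A_0[\mathfrak p^\infty]$ defines a closed immersion $\delta:\cN'\to\cN$. In terms of the uniformizations, $j_g$ is given on supersingular loci by
\[
(a,[x,h])\longmapsto(a,[\delta(x),hg]),
\]
see \cite[\S 8]{RSZ}.

Since $2t+1\le m+1$, there is a vertex lattice $L'$ of type $2t+1$ for $W^{(\mathfrak p)}$. Let $L_0$ be the sum of $L'$ and of the self-dual lattice spanned by the fixed basis of $W^\perp$. It is a vertex lattice of the same type. The closed strata are defined by an inclusion between the Dieudonn\'e module and the vertex lattice, so $\delta$ maps $\cN'_{L'}$ into $\cN_{L_0}$. Both are integral projective varieties of dimension $t$. Hence $\delta$ induces an isomorphism $\cN'_{L'}\simeq\cN_{L_0}$.

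A component of $\widetilde Z_t$ corresponds to a point $a\in\mathcal T$ and to the $\I(F)$-orbit of a pair $(L,gK^{\mathfrak p})$ with $L$ of type $2t+1$. The group $\I$ is a rational variety by the Cayley transform, so $\I(F)$ is dense in $\prod_{v\mid p}\I(F_v)$. We can therefore choose the pair with $L=L_0$ and $g\in\G(\A_f^p)$. The component is then identified by $j_g$ with $\{a\}\times\cN'_{L'}\times\{1\}$, which maps to $\mathcal Y_g$.
\end{proof}

\section{The integral Lefschetz property}

In this section we suppose that $1\le i\le n/2$ and $m\ge 2t_0$, where $t_0:=\lceil i/2\rceil$.

\subsection{The denominator attached to a good prime}

Put
\[
D_i(p):=(u-1)\prod_{t=t_0+1}^{i}\gamma_t^{2t}\,(u^{2t-i}-1)(u^{2t-i-1}-1).
\]
For $t>t_0$ we have $2t-i-1\ge1$, so $D_i(p)$ is a non-zero integer.

\begin{proposition}\label{prop:key}
Let $\mathfrak p\mid p$ be a good prime with $p\neq\ell$. Let $c\in H^i(X_K,\Q_\ell)$ and let $\ov c$ be its image in $H^i(X_K,\Lambda)$. Suppose that $j_g^*\ov c=0$ in $H^i(Y_{g,K'},\Lambda)$ for all $g\in\G(\A_f^p)$. Then $D_i(p)\,\ov c=0$.
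\end{proposition}

\begin{proof}
We pull $c$ and $\ov c$ back to $\mathcal T\times X_K$ and regard them as classes on $\cS$ by \eqref{eq:comparison}. For $t\le i$, let $\ov c_t$ be the restriction of $\ov c$ to $Z_t$. All these $Z_t$ lie in the supersingular locus, because $i\le n/2$.

\medskip
\textbf{Step 1:} We have $\Phi\,\ov c_t=u^i\,\ov c_t$ for all $t\le i$.

The space $H^i(Z_i,\Q_\ell)$ has a $\Phi$-stable filtration whose graded pieces are subquotients of $H^i_c(\cS_t,\Q_\ell)$ for $t_0\le t\le i$. By theorem \ref{thm:lusztig}(3), $\Phi$ is semisimple on the piece of index $t$. Its eigenvalues there belong to $\{u^{2(i-t)},u^{2(i-t)+1}\}$. These sets are pairwise disjoint. Hence $\Phi$ is semisimple on $H^i(Z_i,\Q_\ell)$, and its only possible eigenvalue of absolute value $p^i$ is $u^i$.

The variety $\cS$ and the inclusion $Z_i\subset\cS$ descend to a finite extension $\F_{p^{2f}}$, compatibly with our rational structure on $Z_i$. Since $\cS$ is smooth and projective, the eigenvalues of the corresponding Frobenius on $H^i(\cS,\Q_\ell)$ have absolute value $p^{fi}$ \cite{Del}. It follows that the image of $H^i(\cS,\Q_\ell)$ in $H^i(Z_i,\Q_\ell)$ lies in the $u^i$-eigenspace of $\Phi$. We obtain the claim by restricting to $Z_t$ and changing coefficients.

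\medskip
\textbf{Step 2:} We have $(u-1)\,\ov c_{t_0}=0$.

Since $2\dim Z_{t_0-1}<i$, the class $\ov c_{t_0}$ is the image of some $x\in H^i_c(\cS_{t_0},\Lambda)$. The image of $x$ in $H^i(\widetilde Z_{t_0},\Lambda)$ is $\nu_{t_0}^*\ov c_{t_0}$. It vanishes by lemma \ref{lem:factor} and the hypothesis on $\ov c$. Therefore $x$ comes from $H^{i-1}(\partial,\Lambda)$, where $\partial=\widetilde Z_{t_0}\setminus\cS_{t_0}$ has dimension $t_0-1$.

If $i$ is even, then $i-1>2\dim\partial$ and this group is zero. If $i$ is odd, then $i-1=2\dim\partial$. The irreducible components of $\partial$ are defined over $\F_{p^2}$ by theorem \ref{thm:coxgeom}, so $\Phi$ acts on $H^{i-1}(\partial,\Lambda)$ by $p^{2(t_0-1)}=u^{i-1}$. In both cases $\Phi\,\ov c_{t_0}=u^{i-1}\ov c_{t_0}$. We compare with step 1 and use that $u$ is a unit in $\Z_\ell$.

\medskip
\textbf{Step 3:} Induction on the strata.

Let $t_0<t\le i$, and suppose that $r\,\ov c_{t-1}=0$ for some integer $r$. Then $r\,\ov c_t$ lies in the image of $H^i_c(\cS_t,\Lambda)$. Put $k=i-t$, so that $0\le k<t$. By corollary \ref{cor:polynomial} and step 1,
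\[
\gamma_t^{2t}\,(u^i-u^{2k})(u^i-u^{2k+1})\,r\,\ov c_t=0.
\]
Up to a power of $u$, the coefficient of $r\,\ov c_t$ is the factor of index $t$ in $D_i(p)$. Starting from step 2, we obtain $D_i(p)\,\ov c_i=0$. We conclude by corollary \ref{cor:weakL}.
\end{proof}

\subsection{The choice of the auxiliary prime}

\begin{lemma}\label{lem:prime}
For every prime $\ell$ there is a good prime $\mathfrak p\mid p$ such that $p\ne\ell$ and
\[
v_\ell(D_i(p))\le v_\ell(e(i,d)).
\]
\end{lemma}

\begin{proof}
Put $J=2i+1$. By \eqref{eq:order}, the integer $D_i(p)$ is, up to a sign and a power of $p$, a product of integers $u^j-1$ with $1\le j\le J$. The number of these factors is at most
\[
1+\tfrac i2\big(2i(2i+1)+2\big)\le 5i^3.
\]
Let $\varphi$ be Euler's function and let $s\ge1$ be the smallest integer with $\varphi(\ell^s)>2dJ(J+1)$. Then
\[
\ell^{s-1}\le 2\varphi(\ell^{s-1})\le 4dJ(J+1)=b(i,d).
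\]
It is thus enough to find a good prime such that $u^j\not\equiv1\pmod{\ell^s}$ for $1\le j\le J$.

Consider the elements of $\mathrm{Gal}(E(\mu_{\ell^s})/F)$ which are non-trivial on $E$. Their images under the cyclotomic character form a coset in $(\Z/\ell^s)^\times$ of a subgroup of index at most $[E:\Q]=2d$. This coset has more than $J(J+1)$ elements. The equation $(-a)^j=1$ has at most $2j$ solutions $a\in(\Z/\ell^s)^\times$, and $\sum_{j=1}^J2j=J(J+1)$. Hence there is an element $\sigma$, non-trivial on $E$, whose cyclotomic character $a$ satisfies $(-a)^j\ne1$ for all $j\le J$.

By the Chebotarev density theorem, infinitely many primes of $F$ of degree one have Frobenius $\sigma$. They are inert in $E$ and satisfy $p\equiv a\pmod{\ell^s}$. All but finitely many of them are good.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $Q$ be the cokernel in the statement. It is finitely generated, so it is enough to show that $e(i,d)$ kills every homomorphism $Q\to\Q_\ell/\Z_\ell$, for every prime $\ell$. Such a homomorphism defines a class
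\[
\ov c\in\mathrm{Hom}(H_i(X_K,\Z),\Lambda)=H^i(X_K,\Lambda).
\]
Since $H_i(X_K,\Z)_{\tf}$ is free, $\ov c$ lifts to a class $c\in H^i(X_K,\Q_\ell)$. We also have $H^i(Y_{g,K'},\Lambda)=\mathrm{Hom}(H_i(Y_{g,K'},\Z),\Lambda)$, so $j_g^*\ov c=0$ for all $g$. We apply proposition \ref{prop:key} with the prime given by lemma \ref{lem:prime} and obtain $e(i,d)\,\ov c=0$.
\end{proof}

\section{Applications to the cohomology of ball quotients}

\subsection{Restriction modulo $\ell$}

\begin{corollary}\label{cor:modl}
Suppose that $1\le i\le n/2$, $m\ge2\lceil i/2\rceil$ and $\ell>b(i,d)$. Let $c\in H^i(X_K,\Z)$ be a class whose image in $H^i(X_K,\Z)_{\tf}$ is not divisible by $\ell$. Then for every open subgroup $K'\subset K$ there is $g\in\G(\A_f)$ such that $j_g^*c$ has non-zero image in $H^i(Y_{g,K'},\F_\ell)$.
\end{corollary}

\begin{proof}
There is a class $z\in H_i(X_K,\Z)$ such that $\langle c,z\rangle$ is prime to $\ell$. The integer $e(i,d)$ is also prime to $\ell$. By theorem \ref{thm:main}, $e(i,d)z$ is the sum of a torsion class and of finitely many classes $j_{g*}z_g$. Hence one of the integers $\langle j_g^*c,z_g\rangle$ is prime to $\ell$.
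\end{proof}

\subsection{Divisibility in congruence towers}

For $K=K_\ell K^\ell$, the completed cohomology is
\[
\widetilde H^i(K^\ell):=\varprojlim_s\ \varinjlim_{K'_\ell\subset K_\ell}H^i(X_{K'_\ell K^\ell},\Z/\ell^s).
\]

\begin{corollary}\label{cor:tower}
Suppose that $1\le i\le n/2$, and let $K'\subset K$ be an open subgroup.
\begin{enumerate}
\item The cokernel of $H_i(X_{K'},\Z)\to H_i(X_K,\Z)_{\tf}$ is killed by $e(i,d)$.
\item Let $c\in H^i(X_K,\Z)_{\tf}$. If its pullback is divisible by an integer $r$ in $H^i(X_{K'},\Z)_{\tf}$, then $e(i,d)\,c$ is divisible by $r$ in $H^i(X_K,\Z)_{\tf}$.
\item If $K=K_\ell K^\ell$, then the map $H^i(X_K,\Q_\ell)\to\widetilde H^i(K^\ell)[1/\ell]$ is injective.
\end{enumerate}
\end{corollary}

\begin{proof}
For $W=V$, every map $j_g$ is isomorphic to the covering $X_{K'}\to X_K$. Thus (1) is a case of theorem \ref{thm:main}. In (2), the linear form $c$ takes values in $r\Z$ on the image of $H_i(X_{K'},\Z)$, and we apply (1).

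For (3), let $c\in H^i(X_K,\Z_\ell)$ have image zero in $\widetilde H^i(K^\ell)$. For every $s$ there is a level $K'$ at which $c$ vanishes modulo $\ell^s$. By (1), the linear form $e(i,d)\,c$ on $H_i(X_K,\Z)$ takes values in $\ell^s\Z_\ell$. Since $s$ is arbitrary, $c$ is a torsion class.
\end{proof}

\subsection{Torsion classes}\label{sec:torsion}

\begin{proof}[Proof of proposition \ref{prop:counter}]
Fix a small level. Let $v$ be a prime of $F$ which splits in $E$ and at which this level is $\mathrm{GL}_{n+1}(\OO_{F_v})$, and let $q$ be the cardinality of its residue field. Embed the field $\F_{q^{n+1}}$ in $M_{n+1}(\F_q)$. We define $K$ by replacing the component at $v$ with the inverse image of $\F_{q^{n+1}}^\times$.

Put $\Gamma=\G(F)\cap K$, so that $\Gamma\backslash\B^n$ is a connected component of $X_K$. Reduction at $v$ gives a homomorphism $\Gamma\to\F_{q^{n+1}}^\times$. By strong approximation for $\mathrm{SU}(V)$, its image contains the cyclic group of elements of norm one, which has order $(q^{n+1}-1)/(q-1)$. Extending it trivially to the other components, we obtain a homomorphism
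\[
\rho:H_1(X_K,\Z)\longrightarrow\F_{q^{n+1}}^\times.
\]
A loop in $\Gamma\backslash\B^n$ which comes from some $Y_{g,K}$ is represented by an element of $\Gamma$ conjugate to an element of $\rH(F)$. Since $W\ne V$, this element has the eigenvalue $1$. The only element of $\F_{q^{n+1}}^\times$ with the eigenvalue $1$ is the identity. Hence $\rho$ factors through the cokernel in the statement. The exponent of this cokernel is therefore at least $(q^{n+1}-1)/(q-1)$, and $q$ can be taken arbitrarily large.
\end{proof}

\begin{remark}
The same construction shows that, for $i=1$, the hypothesis $n\ge 2i$ in corollary \ref{cor:tower}(1) cannot be weakened. If $n=1$, then $X_K$ is a compact curve and $H_1(X_K,\Z)$ is torsion free. The homomorphism $\rho$ vanishes on the image of $H_1(X_{K'},\Z)$, where $K'\subset K$ is the kernel of reduction at $v$.
\end{remark}

\end{document}
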